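\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Prop}[Thm]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Rem}[Thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Pli}{\operatorname{Pli}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\Db}{\mathrm{D}^b}
\newcommand{\mbC}{\mathbb{C}}
\newcommand{\mbP}{\mathbb{P}}
\newcommand{\mbQ}{\mathbb{Q}}
\newcommand{\mbZ}{\mathbb{Z}}
\newcommand{\mbK}{\mathbb{K}}
\newcommand{\mcO}{\mathcal{O}}

\title[Derived invariance of rationality and solidity]{On the derived invariance of rationality and birational solidity of 3-folds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a smooth rationally connected $3$-fold carrying no genus one fibration of index at least $5$.
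We prove that every Fourier--Mukai partner of $X$ is birational to $X$, with one possible exception among conic bundles.
In particular the derived category of $X$ decides whether $X$ is rational and whether it is birationally solid.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction} \label{sec:intro}

Varieties are complex unless another field is named.
A rationally connected variety is \textit{birationally solid} (or \textit{solid}) if every Mori fiber space birational to it is a Fano variety.
Solidity is a strong form of nonrationality.
For weighted hypersurfaces of dimension $3$ it is completely understood.

\begin{Thm}[{Cheltsov--Park \cite{CP}, Abban--Cheltsov--Park \cite{ACP}, Okada \cite{Ok}}] \label{thm:100}
A quasi-smooth terminal Fano $3$-fold weighted hypersurface is solid exactly when it has index $1$ or belongs to one of the families $100$, $101$, $102$, $103$, $110$.
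In these cases all its Mori fiber space models have anticanonical degree at most $4$.
\end{Thm}

Results of this kind are obtained by following Sarkisov links, and they produce no invariant of cohomological nature which accounts for the nonrationality.
The derived category is a natural candidate for such an invariant.
This raises a basic question: if two smooth rationally connected $3$-folds have equivalent derived categories, can one be rational and the other nonrational, or even solid?
When the anticanonical class is positive, the answer is known.

\begin{Thm}[{Bondal--Orlov \cite{BO}, Kawamata \cite{Ka}}]
Let $X$ and $Y$ be smooth projective varieties with $\Db (X) \cong \Db (Y)$.
If $-K_X$ is ample, then $X \cong Y$.
If $-K_X$ is big, then $X$ and $Y$ are birational.
\end{Thm}

Rational connectedness does not imply this positivity, and a rational $3$-fold can have infinitely many Fourier--Mukai partners \cite{Le}.
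Partners of $3$-folds of positive Kodaira dimension are studied by Toda \cite{To}, and general criteria for partners to be birational by Lieblich--Olsson \cite{LO}.
Our main result needs no positivity and no bound on the Picard number.
Genus one fibrations are understood to have complete general fibers (Definition~\ref{def:g1}).

\begin{Thm} \label{thm:main}
Let $X$ be a smooth projective rationally connected $3$-fold which has no genus one fibration of index at least $5$.
Let $Y$ be a smooth projective variety with $\Db (Y) \cong \Db (X)$.
Then either $Y$ is birational to $X$, or each of $X$ and $Y$ is birational to a standard conic bundle over $\mbP^2$ with discriminant of degree $6$.
\end{Thm}

The conic bundles in the second alternative are neither rational nor solid.

\begin{Cor} \label{cor:main}
In the setting of Theorem~\ref{thm:main}, $X$ is rational if and only if $Y$ is rational, and $X$ is solid if and only if $Y$ is solid.
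In the latter case $\Pli (X) = \Pli (Y)$.
\end{Cor}

For solid $3$-folds of small degree, an anticanonical pencil can replace the assumption on fibrations.

\begin{Thm} \label{thm:solid}
Let $X$ be a smooth projective solid $3$-fold whose Mori fiber space models all have anticanonical degree at most $6$, for example any smooth model of a solid hypersurface in Theorem~\ref{thm:100}.
If $h^0 (X, -K_X) \ge 2$, then every Fourier--Mukai partner of $X$ is birational to $X$.
\end{Thm}

\begin{Rem}
We do not answer the above question in full.
The derived invariance of rationality remains open here for $3$-folds with a genus one fibration of index at least $5$.
We also do not decide whether the second alternative in Theorem~\ref{thm:main} contains nonbirational pairs.
It concerns only K3 fibrations whose generic fiber has Picard lattice $\langle 2 \rangle \oplus \langle -20 \rangle$.
\end{Rem}

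We describe the proof and the plan of the paper.
In Section~\ref{sec:prelim} we reduce to the case where $X$ and $Y$ are fibered in anticanonical K3 surfaces over $\mbP^1$ and their generic fibers are derived equivalent over $\mbC (t)$.
This step follows the approach through supports of kernels used in \cite{Ka}, \cite{To} and \cite{LO}.
The difficulty is that the generic fibers need not be isomorphic, and that we have no list of such fibrations to consult.
A priori, the minimal model program on $X$ could end with a very singular Fano $3$-fold of unknown birational type.

We get around this by arithmetic.
In Section~\ref{sec:lattice} we show that the Picard lattice of a K3 surface with a nontrivial partner satisfies a strong divisibility condition.
In Section~\ref{sec:pencil} we deduce that the output of the minimal model program has at most one singular point, and we express the lattice through the base curves of the anticanonical pencil.
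In Sections~\ref{sec:fano} and \ref{sec:fib} we show that these curves are too small for the divisibility condition, except on varieties whose birational type is known.
The theorems are proved at the end of Section~\ref{sec:fib}.

\section{Preliminaries} \label{sec:prelim}

\subsection{Notation and basic definitions}

Mori fiber spaces are $\mbQ$-factorial and terminal, and a \textit{Mori-Fano} variety is a Mori fiber space over a point.
We write $\Pli (X)$ for the set of Mori fiber spaces birational to $X$, up to square birational equivalence (see \cite{Ok}).
A \textit{standard conic bundle} is a smooth $3$-dimensional Mori fiber space over a smooth surface.
We set $\mbK = \mbC (t)$.

\begin{Def} \label{def:g1}
A \textit{genus one fibration} on $X$ is a smooth projective morphism $X^{\circ} \to B^{\circ}$ from a dense open subset of $X$ whose fibers are curves of genus one.
Its \textit{index} is the least positive degree of a divisor on the generic fiber.
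\end{Def}

\begin{Def}
Let $X$ be a smooth projective $3$-fold with $H^1 (\mcO_X) = H^2 (\mcO_X) = 0$.
A \textit{K3 pencil} on $X$ is a pencil in $|{-K_X}|$ whose generic member is geometrically integral and birational to a K3 surface $S$ over $\mbK$.
Its \textit{lattice} is $\Pic S$.
\end{Def}

Since $\operatorname{Br} \mbK = 0$, this is the Galois invariant part of the geometric Picard lattice.

Unless stated otherwise, a lattice $\Lambda$ is even and of signature $(1, \rk \Lambda - 1)$.
A \textit{root} is a vector of square $-2$.
We call $\Lambda$ \textit{anisotropic} if it has no nonzero vector of square $0$.
The discriminant group $\Lambda^*/\Lambda$, with its quadratic form, is denoted by $A_{\Lambda}$.

\begin{Def}
A lattice $\Lambda$ is \textit{tight} if, for every lattice $\Lambda'$ of the same rank, every isometry $A_{\Lambda'} \to A_{\Lambda}$ is induced by an isometry $\Lambda' \to \Lambda$.
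\end{Def}

\subsection{Known birational types}

\begin{Thm} \label{thm:fano}
Let $V$ be a Mori-Fano $3$-fold and set $N = (-K_V)^3$.
\begin{enumerate}
\item \textup{(\cite{IP}, \cite{Na}, \cite{JR})} Suppose that $V$ is Gorenstein.
Then $V$ has index $1$ and $N \in \{2, 4, \dots, 18, 22\}$, or $V$ has index $2$ and $N \in \{8, 16\}$, or $V$ is a smooth cubic, or $V$ is rational.
If $V$ is smooth of index $1$ and $N \ge 12$, then $V$ is rational for $N \ne 14$ and birational to a smooth cubic for $N = 14$.
\item \textup{(\cite{Ta}, \cite{Sa})} Suppose that $V$ has exactly one singular point, of type $\frac{1}{2} (1, 1, 1)$.
Then $2 N$ is odd, and either $2 N \le 29$ or $V$ is rational.
\end{enumerate}
\end{Thm}

In (2), Riemann--Roch gives $2 N = 4 h^0 (-K_V) - 11$.
If $-2 K_V$ generates $\Pic V$, then $h^0 (-K_V) \le 10$ by \cite[Main Theorem]{Ta}.
Otherwise $V$ is $\mbP (1, 1, 1, 2)$ or a cubic in $\mbP (1, 1, 1, 1, 2)$ by \cite{Sa}.

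We write $J (X)$ for the principally polarized intermediate Jacobian.

\begin{Thm}[{\cite{CG}}] \label{thm:CG}
The product of the indecomposable factors of $J (X)$ which are not Jacobians of curves is a birational invariant.
The intermediate Jacobian of a smooth cubic $3$-fold is indecomposable, is not a Jacobian, and determines the cubic.
\end{Thm}

\begin{Thm}[{\cite{Be}, \cite{Pa}; see \cite{Pr}}] \label{thm:conic}
Let $V \to \mbP^2$ be a standard conic bundle with discriminant of degree $d$.
If $d \le 4$, then $V$ is rational.
If $d = 5$, then $V$ is rational or birational to a smooth cubic.
If $d \ge 6$, then $J (V)$ is not a product of Jacobians.
\end{Thm}

The next lemma is well known (cf.\ \cite{Pe}).

\begin{Lem} \label{lem:IJ}
Let $X$ be a smooth projective rationally connected $3$-fold and $Y$ a Fourier--Mukai partner.
Then $H^i (\mcO_Y) = 0$ for $i > 0$, and $J (X) \cong J (Y)$.
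\end{Lem}

\begin{proof}
The Hodge numbers of $X$ and $Y$ agree by \cite{PS}.
On both varieties $H^1 = 0$ and $H^6$ is torsion free.
By the Atiyah--Hirzebruch spectral sequence, the Chern character therefore identifies $K^1_{\mathrm{top}}$ with $H^3 (-, \mbZ)$ modulo torsion.
The equivalence induces an isomorphism on $K^1_{\mathrm{top}}$.
It respects the Hodge decomposition of $H^3$ and the Mukai pairing, which on $H^3$ is the cup product up to a universal constant.
\end{proof}

\subsection{Framework of the proof}

\begin{Prop} \label{prop:tri}
Let $X$ be a smooth projective rationally connected $3$-fold and $Y$ a Fourier--Mukai partner.
Then one of the following holds.
\begin{enumerate}
\item $X$ and $Y$ are birational.
\item $X$ and $Y$ have genus one fibrations over the same base, with generic fibers $C$ and $\Pic^k (C)$ for some $k$ prime to the index of $C$.
\item $|{-K_X}|$ and $|{-K_Y}|$ are base point free K3 pencils, and their generic members are derived equivalent over $\mbK$.
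\end{enumerate}
\end{Prop}

\begin{proof}
Let $P$ be the kernel of an equivalence and $Z \subset X \times Y$ its support.
The projections $p \colon Z \to X$ and $q \colon Z \to Y$ are surjective with connected fibers, and $p^* K_X$ and $q^* K_Y$ have the same degree on every curve in $Z$ (see \cite[Section 6.2]{Hu}).
Set $R_0 (x) = \{x\}$ and $R_{n+1} (x) = p q^{-1} q p^{-1} (R_n (x))$.
Lifting curves to $Z$, we see by induction that
\begin{equation} \label{eq:Ktriv}
(K_X \cdot \Gamma) = 0 \quad \text{for every curve } \Gamma \subset R_n (x).
\end{equation}

The sets $\bigcup_n R_n (x)$ are the classes of an equivalence relation.
By Campana's quotient theorem (\cite{Ca}; see \cite[Chapter 5]{De}), there are a dense open set $X^{\circ} \subset X$, a proper morphism $X^{\circ} \to B^{\circ}$ and an integer $n$ such that the fiber through any $x \in X^{\circ}$ is the class of $x$ and equals $R_n (x)$.
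The same construction gives $Y^{\circ} \to B'^{\circ}$.
We may assume that both morphisms are smooth.

Let $U \subset X$ be a dense open set which is a union of classes, and set $U' = q p^{-1} (U)$.
Then $U'$ is open and $p^{-1} (U) = q^{-1} (U')$.
Hence $P$ and the inverse kernel, which has the same support, restrict to mutually inverse kernels for $U$ and $U'$.
Convolution gives ring isomorphisms
\[
H^0 (U, \mcO) \cong \operatorname{End} (P|_{U \times U'}) \cong H^0 (U', \mcO),
\]
and the equivalence $\Db (U) \cong \Db (U')$ is linear over this ring.
Passing to the limit over $U$, we identify $\mbC (B^{\circ})$ with $\mbC (B'^{\circ})$ and obtain a derived equivalence of the generic fibers over this field.

By \eqref{eq:Ktriv}, $\dim B^{\circ} > 0$.
If $\dim B^{\circ} = 3$, then (1) holds.
If $\dim B^{\circ} = 2$, then the generic fibers have genus one.
By \cite[Theorem 1.1]{AKW} they are $C$ and $\Pic^k (C)$ with $k$ prime to the period of $C$, hence to its index.
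This is (2).

Suppose that $\dim B^{\circ} = 1$.
Then both maps extend to morphisms onto $\mbP^1$.
The relation $x' \in R_n (x)$ is closed, so every fiber of $X \to \mbP^1$ lies in some $R_n (x)$.
The canonical class of a general fiber $F$ is numerically trivial, hence torsion.
Thus a multiple of $K_X$ is supported on fibers, and \eqref{eq:Ktriv} with Zariski's lemma gives $-K_X \equiv \varepsilon F$ for some $\varepsilon \in \mbQ$.
By Riemann--Roch,
\[
1 = \chi (\mcO_X) = \varepsilon \, c_2 (F)/24, \qquad c_2 (F) \in \{0, 12, 24\}.
\]
So $\varepsilon$ is an integer.
As $\Pic X$ is torsion free, $-K_X \sim \varepsilon F$ and $K_F \sim 0$.
Hence $F$ is a K3 surface and $\varepsilon = 1$.

A general fiber $F'$ of $Y$ is a partner of a K3 surface, hence a K3 surface, and the same computation gives $-K_Y \equiv F'$.
Finally $h^0 (-K_Y) = h^0 (-K_X) = 2$ by \cite[Section 6.1]{Hu}, so $-K_Y \sim F'$.
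\end{proof}

The following is a version over $\mbK$ of the usual lattice count of partners of a K3 surface \cite{HLOY}.

\begin{Prop} \label{prop:torelli}
Let $S$ and $S'$ be K3 surfaces over $\mbK$ which are derived equivalent over $\mbK$.
Then $\Pic S$ and $\Pic S'$ have the same rank and isometric discriminant forms.
If $\Pic S$ is tight, then $S \cong S'$.
\end{Prop}

\begin{proof}
Spread out the surfaces and the kernel over an open set $U \subset \mbP^1$.
Take a very general point $u \in U$ and set $G = \pi_1 (U, u)$.
The kernel gives a $G$-equivariant isometry of the Mukai lattices at $u$, whose parallel transports are all Hodge isometries.
It preserves the $G$-invariant algebraic parts, which are $H^0 \oplus \Pic S \oplus H^4$ and its analogue for $S'$.
Hence it restricts to an equivariant isometry between the orthogonal complements of $\Pic S'$ and $\Pic S$ in $H^2$.
Since $H^2$ is unimodular, this proves the first assertion.

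If $\Pic S$ is tight, this isometry extends to an equivariant Hodge isometry $\varphi \colon H^2 (S'_u, \mbZ) \to H^2 (S_u, \mbZ)$.
For a suitable sign there is a unique element $w$ of the Weyl group such that $\pm w \varphi$ matches the ample cones.
By uniqueness $w$ commutes with $G$.
It acts trivially on the transcendental local system.
After shrinking $U$, we thus obtain an isomorphism of variations of Hodge structure matching relatively ample classes.
By the global Torelli theorem it comes from an isomorphism of the polarized families.
This is algebraic, since the scheme of polarized isomorphisms is finite over $U$.
\end{proof}

\section{Tight lattices} \label{sec:lattice}

We set $\Lambda_p = \Lambda \otimes \mbZ_p$ and $Q (x) = x^2/2$.
Let $\widetilde{O} (\Lambda_p)$ be the group of isometries acting trivially on $\Lambda_p^*/\Lambda_p$.
It contains the reflection in any $x \in \Lambda_p$ for which $Q (x)$ is a unit.

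\subsection{Criteria for tightness}

The first two lemmas are standard (see \cite{Ni}, \cite{MM}).

\begin{Lem} \label{lem:adelic}
Suppose that every isometry of $\Lambda$ over the finite ad\`eles is a product $\gamma u$ with $\gamma \in O (\Lambda \otimes \mbQ)$ and $u \in \prod_p \widetilde{O} (\Lambda_p)$.
Then $\Lambda$ is tight.
\end{Lem}

\begin{proof}
An isometry $\varphi \colon A_{\Lambda'} \to A_{\Lambda}$ lifts to isometries $\varphi_p \colon \Lambda'_p \to \Lambda_p$ for all $p$ by \cite[Section 1.9]{Ni}.
By the Hasse--Minkowski theorem we may assume $\Lambda' \otimes \mbQ = \Lambda \otimes \mbQ$.
Write $(\varphi_p^{-1})_p = \gamma u$.
Then $\gamma^{-1}$ maps $\Lambda'$ onto $\Lambda$ and induces $\varphi$.
\end{proof}

Let $\theta = (\det, \text{spinor norm})$, normalized so that the reflection in $x$ is sent to $(-1, Q (x))$.
Set
\[
\Gamma_p = \{\pm 1\} \times \mbZ_p^{\times}/(\mbZ_p^{\times})^2, \qquad \Sigma_p = \Gamma_p \cap \theta (\widetilde{O} (\Lambda_p)).
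\]

\begin{Lem} \label{lem:spinor}
Suppose that $\rk \Lambda \ge 3$ and that $\prod_p \Gamma_p$ is generated by $\prod_p \Sigma_p$ and the diagonal subgroup $\{\pm 1\} \times \{\pm 1\}$.
Then $\Lambda$ is tight.
\end{Lem}

\begin{proof}
As $\Lambda$ is indefinite of rank at least $3$, $\theta$ maps $O (\Lambda \otimes \mbQ)$ onto $\{\pm 1\} \times \mbQ^{\times}/(\mbQ^{\times})^2$.
Let $g$ be an adelic isometry.
Multiplying it on the left by a rational isometry, we may assume $\theta (g) \in \prod \Gamma_p$.
By hypothesis we may then arrange $\theta (g) = 1$, multiplying on the left by a rational isometry and on the right by an element of $\prod \widetilde{O} (\Lambda_p)$.
Now apply strong approximation for the spin group and Lemma~\ref{lem:adelic}.
\end{proof}

\begin{Lem} \label{lem:tight}
A lattice $\Lambda$ is tight in each of the following cases.
\begin{enumerate}
\item $\Lambda = \langle 2 n \rangle$ with $n \le 5$.
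\item There are $f, x \in \Lambda$ with $f^2 = 0$ and $1 \le f \cdot x \le 4$.
\item $\rk \Lambda = 2$, $\Lambda$ has a vector of square $\pm 2$, and $\delta := - \det \Lambda$ satisfies $\delta \le 45$ and $\delta \notin \{25, 36, 40\}$.
\end{enumerate}
\end{Lem}

\begin{proof}
(1) Here $O (A_{\Lambda}) = \{\pm 1\}$.

(2) Suppose first that $\rk \Lambda = 2$.
Then $\Lambda$, and any binary lattice of the same determinant, has a Gram matrix $\left(\begin{smallmatrix} 0 & d \\ d & 2 c \end{smallmatrix}\right)$ with $0 \le c < d \le 4$.
The discriminant forms of these ten lattices are pairwise distinct.
Their isometry groups are generated by $-1$, together with the exchange of the basis vectors when $c = 0$, and with the sign changes when $\Lambda \cong \langle 4 \rangle \oplus \langle -4 \rangle$.
So $\Lambda$ is tight.

Suppose that $\rk \Lambda \ge 3$, and set $d = f \cdot x$ and $c = Q (x)$.
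If $p \nmid d$, then $f$ and $x$ span a hyperbolic plane over $\mbZ_p$, so $Q$ represents every unit and $\Sigma_p = \Gamma_p$.
If $d = 3$, the diagonal subgroup maps onto $\Gamma_3$.
If $d \in \{2, 4\}$, consider the $2$-adic isometry
\[
f \mapsto 5 f, \qquad x \mapsto \frac{1}{5} x + \frac{24 c}{5 d} f,
\]
extended by the identity on the orthogonal complement.
It moves the dual basis $f/d$, $x/d - 2 c f/d^2$ by vectors in $\mbZ_2 f + \mbZ_2 x$, so it lies in $\widetilde{O} (\Lambda_2)$.
Its image under $\theta$ is $(1, 5)$, which generates $\Gamma_2$ together with the diagonal subgroup.
In all cases Lemma~\ref{lem:spinor} applies.

(3) If $\delta$ is a square, then $\delta \le 16$ and (2) applies.
Otherwise $(\Lambda, \pm Q)$ is the real quadratic order $R$ of discriminant $\delta$ with its norm form, and $\Lambda^* = \delta^{-1/2} R$.
For all nonsquare discriminants $\delta \le 45$ other than $40$ we have $\Pic R = 0$.

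Let $g$ be an adelic isometry.
Using the reflection in the vector of square $\pm 2$, we may assume $\det g_p = 1$ for all $p$.
By Hilbert's Theorem 90, $g$ is multiplication by $a/\bar{a}$ for an id\`ele $a$.
As $\Pic R = 0$, we have $a = \alpha u$ with $\alpha \in R \otimes \mbQ$ and $u \in \widehat{R}^{\times}$.
Since $u - \bar{u} \in \delta^{1/2} \widehat{R}$, the element $u/\bar{u}$ acts trivially on $A_{\Lambda}$.
Lemma~\ref{lem:adelic} applies.
\end{proof}

\subsection{A divisibility condition}

For $e \in \Lambda$ with $e^2 = \pm 2$, we set
\[
\delta_e (x) = (x \cdot e)^2 - e^2 x^2 = - e^2 (x^{\perp})^2,
\]
where $x^{\perp}$ is the orthogonal projection of $x$ to $e^{\perp}$.
This is the negative of the Gram determinant of $e$ and $x$.

\begin{Prop} \label{prop:div}
Suppose that $\rk \Lambda \ge 3$, that $\Lambda$ is not tight, and that $e \in \Lambda$ has square $\pm 2$.
Then $\delta_e = \Delta \psi$, where $\Delta > 1$ is a fundamental discriminant and $\psi$ is a quadratic form whose values on $\Lambda$ are integers congruent to $0$ or $1$ modulo $4$.
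In particular $\Delta = 5$ or $\Delta \ge 8$.
The symmetric bilinear form with $\langle x, x \rangle = \psi (x)$ is integral on $\Lambda$.
\end{Prop}

\begin{proof}
Write $\varepsilon = Q (e) = \pm 1$.
Let $G_p \subset \mbZ_p^{\times}$ be generated by the squares and the unit values of $\varepsilon Q$ on $\Lambda_p$.
Reflections show that $\Sigma_p$ contains $(-1, \varepsilon)$ and $\{1\} \times G_p$.
By Lemma~\ref{lem:spinor}, the finite group $\prod \mbZ_p^{\times}/G_p$ is not generated by $-1$.
So it has a nontrivial character $\prod \chi_p$ which is trivial on $-1$.
This is the character of a fundamental discriminant $\Delta > 1$, and $\chi_p \ne 1$ exactly when $p \mid \Delta$.

Fix $x \in \Lambda$.
The function $n \mapsto \varepsilon Q (x + n e)$ is a monic quadratic polynomial of discriminant $\delta_e (x)$, and $\chi_p$ is trivial on its unit values.
If $p$ is odd and $p \nmid \delta_e (x)$, such a polynomial takes a nonresidue value modulo $p$.
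Hence every odd prime factor of $\Delta$ divides $\delta_e (x)$.
If $\Delta$ is odd, then $\Delta \equiv 1$ and $\delta_e (x) \equiv 0, 1 \pmod 4$, which gives the assertion on the values of $\psi$.

Suppose that $\Delta$ is even.
Then $x \cdot e$ is even, because an even unimodular binary lattice over $\mbZ_2$ has every unit as a value of $Q$.
So $m = \delta_e (x)/4$ is an integer, and $\chi_2$ is trivial on all odd numbers of the form $n^2 - m$.
This gives the last column of the following table.
\[
\begin{array}{c|c|c}
\Delta & \ker \chi_2 \text{ modulo } 8 & \text{condition on } m \\ \hline
4 \Delta', \ \Delta' \equiv 3 \pmod 4 & \{1, 5\} & m \equiv 0, 3 \pmod 4 \\
8 \Delta', \ \Delta' \equiv 1 \pmod 4 & \{1, 7\} & m \equiv 0, 2 \pmod 8 \\
8 \Delta', \ \Delta' \equiv 3 \pmod 4 & \{1, 3\} & m \equiv 0, 6 \pmod 8
\end{array}
\]
In each row $4 m/\Delta$ is an integer congruent to $0$ or $1$ modulo $4$.

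Finally $2 \langle x, y \rangle \in \mbZ$, and $4 \langle x, y \rangle = \psi (x + y) - \psi (x - y) \not\equiv 2 \pmod 4$.
Hence $\langle x, y \rangle \in \mbZ$.
\end{proof}

\begin{Cor} \label{cor:tworoots}
If two roots of $\Lambda$ span a negative definite plane, then $\Lambda$ is tight.
\end{Cor}

\begin{proof}
Here $\rk \Lambda \ge 3$, and the roots $r, r'$ satisfy $\delta_r (r') \in \{-3, -4\}$.
\end{proof}

\section{K3 pencils on Mori fiber spaces} \label{sec:pencil}

We fix the following notation until the proofs of the main theorems.
\begin{itemize}
\item $X$ carries a K3 pencil with K3 surface $S$, and $\Lambda = \Pic S$ is \emph{not tight}.
\item $V \to T$ is a Mori fiber space obtained from $X$ by the minimal model program.
\item $B \subset V$ is the base locus of the induced pencil in $|{-K_V}|$, and $\bar{S} \subset V_{\mbK}$ is its generic member.
\end{itemize}

\subsection{Singularities}

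\begin{Lem} \label{lem:model}
The variety $V \setminus B$ is smooth.
The surface $\bar{S}$ has Du Val singularities, and $S$ is its minimal resolution.
The space $\Lambda \otimes \mbQ$ is spanned by the pullback of $\Pic V$ and the curves on $S$ lying over $B$.
\end{Lem}

\begin{proof}
At each step of the program, the contracted curves meet every member of the pencil, and the flipped curves lie in every member.
So each step is an isomorphism over the complement of the new base locus, and $V \setminus B$ is smooth.

The surface $\bar{S}$ is Cohen--Macaulay with trivial dualizing sheaf.
If it were nonnormal or had a singularity worse than Du Val, its minimal desingularization would have a nonzero effective anticanonical divisor.
This is impossible for a surface birational to $S$.

The last assertion holds because $\bar{S} \setminus B$ is the generic fiber of $V \setminus B \to \mbP^1$ and $V$ is $\mbQ$-factorial.
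\end{proof}

A singular point of $\bar{S}$ lies either over a closed point of $B$ or over the generic point of a curve in $B$.
We call it \textit{fixed} in the first case.

\begin{Lem} \label{lem:fixed}
The surface $\bar{S}$ has at most one fixed singular point.
If there is one, then the sum $r$ of its exceptional curves is a root, and it spans the Galois invariant divisors supported on these curves.
The variety $V$ is smooth outside this point, and at this point it is Gorenstein or of type $\frac{1}{2} (1, 1, 1)$.
\end{Lem}

\begin{proof}
The sum of the curves in a connected Galois invariant part of a Dynkin diagram is a root of $\Lambda$.
By Corollary~\ref{cor:tworoots}, there is at most one fixed singular point, and its diagram has no proper nonempty part of this kind.
The center of a tree is invariant.
So the point has type $A_1$, or type $A_2$ with the two curves exchanged by the Galois group.

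Let $P \in B$ be a singular point of $V$, of index $m$.
If $m = 1$, then $\bar{S}$ is Cartier at $P$, hence singular there.
Suppose that $m > 1$.
The preimage of $\bar{S}$ in the index one cover is a Cartier divisor on a Cohen--Macaulay germ, so it remains connected after removing the point over $P$.
Hence $K_V|_{\bar{S}}$ is a Galois invariant element of order $m$ in the geometric local class group of $\bar{S}$.
In particular $\bar{S}$ is singular at $P$.
For type $A_2$ the Galois group acts on this group $\mbZ/3$ by $-1$, which is impossible.
So the type is $A_1$ and $m = 2$.
The preimage of $\bar{S}$ is then smooth, and therefore so is the index one cover.
\end{proof}

\subsection{Base curves}

Let $H \in \Lambda \otimes \mbQ$ be the pullback of $-K_V$.
If there is no fixed singular point, $r$ is to be omitted from the next statement.

\begin{Lem} \label{lem:pieces}
There are nonzero effective classes $D_1, \dots, D_s \in \Lambda$ and a number $c \in \mbQ$ with the following properties.
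\begin{enumerate}
\item $H = D_1 + \cdots + D_s + c r$, and $D_i^2 \ge -2$ for all $i$.
\item The direct image of each $D_i$ on $V_{\mbK}$ is an irreducible component of $B_{\mbK}$.
\item $\Lambda \otimes \mbQ$ is spanned by the pullback of $\Pic V$, the classes $D_i$, and $r$.
\end{enumerate}
\end{Lem}

\begin{proof}
The class $H$ is the pullback of the divisor cut on $\bar{S}$ by a general member of the pencil defined over $\mbC$.
This divisor is supported on $B$.
Let $C \subset B$ be a component, of multiplicity $m$.

As $\bar{S}$ is normal, there are analytic coordinates at a general point of $C$ in which $C = (x = y = 0)$ and the pencil is generated by $x$ and $a x + y^m$ for some function $a$.
Thus $\bar{S}$ is given by $(t + a) x + y^m = 0$.
If $m = 1$ or $a|_C$ is constant, then $\bar{S}$ has no singular point over the generic point of $C$.
In this case we take $m$ copies of the proper transform of $C$, which we again denote by $C$.

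Otherwise the singular points over the generic point of $C$ are the zeros of $t + a|_C$.
These zeros are simple and conjugate, so the points have type $A_{m-1}$, and $C$ meets an end of each exceptional chain.
Let $E_j$ be the sum of the $j$th curves of the chains, counted from $C$.
The contribution of $C$ to $H$, apart from a multiple of $r$, is
\[
m C + \sum_{j=1}^{m-1} (m - j) E_j = \sum_{j=0}^{m-1} (C + E_1 + \cdots + E_j).
\]
We take the $m$ summands on the right.
Each has square $C^2$, and $C^2 \ge -2$ because $C$ is geometrically irreducible.
This proves (1) and (2), and (3) follows from Lemmas~\ref{lem:model} and \ref{lem:fixed}.
\end{proof}

\section{Mori-Fano 3-folds} \label{sec:fano}

In this section $T$ is a point.
We set $N = (-K_V)^3 = H^2$.
Then $H \cdot D_i > 0$ for all $i$, and $\Lambda \otimes \mbQ$ is spanned by the $D_i$ and $r$.

\begin{Lem} \label{lem:ineq}
Suppose that $\rk \Lambda \ge 3$.
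If there is a fixed singular point, set $e = r$.
Otherwise let $e$ be one of the $D_i$ of least $H$-degree, and suppose that it is a root.
Then $\delta_e (H) \ge 20$.
If $\Lambda$ is anisotropic, then either $\delta_e (H) \ge 64$, or $\delta_e (H) \ge 40$ and $5 \mid \delta_e (H)$.
\end{Lem}

\begin{proof}
Write $\delta_e = \Delta \psi$ as in Proposition~\ref{prop:div}.
We claim that each $D_i^{\perp}$ lies in the closed positive cone containing $H$.

Set $D = D_i$.
The number $\delta_e (D) = (D \cdot e)^2 + 2 D^2$ is at least $-4$ and is divisible by $\Delta \ge 5$.
So it is nonnegative, that is, $(D^{\perp})^2 \ge 0$.
If $D \cdot e \ge 0$, then
\[
H \cdot D^{\perp} = H \cdot D + \tfrac{1}{2} (D \cdot e) (H \cdot e) > 0,
\]
as required.
Suppose that $D \cdot e < 0$.
If $D^2 = -2$, then $D \cdot e \le -2$ because $\delta_e (D) \ge 0$.
Hence in all cases $(D - e)^2 = D^2 - 2 - 2 D \cdot e \ge 0$.
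Also $H \cdot (D - e) \ge 0$ by the choice of $e$.
So $D - e$ lies in the closed positive cone, and so does its projection $D^{\perp}$.
The claim is proved.

The vectors $D_i^{\perp}$ span $e^{\perp}$, so two of them, say $D_1^{\perp}$ and $D_2^{\perp}$, are linearly independent.
By the Hodge index theorem, all $\langle D_i, D_j \rangle$ are nonnegative and $\langle D_1, D_2 \rangle > (\psi (D_1) \psi (D_2))^{1/2}$.
Therefore
\[
\psi (H) = \psi (D_1 + \cdots + D_s) \ge \psi (D_1) + \psi (D_2) + 2 \langle D_1, D_2 \rangle \ge 2.
\]
Since $\psi (H) \equiv 0, 1 \pmod 4$, we get $\psi (H) \ge 4$.

If $\Lambda$ is anisotropic, then $\psi (D_1), \psi (D_2) \ge 1$ and $\langle D_1, D_2 \rangle \ge 2$.
Thus $\psi (H) \ge 6$, and hence $\psi (H) \ge 8$.
The lemma follows because $\Delta = 5$ or $\Delta \ge 8$.
\end{proof}

\begin{Prop} \label{prop:fano}
We have $N > 6$.
If $\Lambda$ is anisotropic, then $V$ is rational, or a smooth cubic, or smooth of index $1$ with $N = 14$.
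\end{Prop}

\begin{proof}
Suppose that one of the assertions fails.
By Lemma~\ref{lem:fixed} and Theorem~\ref{thm:fano}, we are then in one of two situations.
\begin{enumerate}
\item[(A)] $N \le 6$.
\item[(B)] $\Lambda$ is anisotropic, and either $2 N \le 36$ or $2 N = 44$.
If $V$ is smooth, then it has index $1$ and $N \le 10$, or index $2$ and $N \in \{8, 16\}$.
\end{enumerate}
We show that both contradict the assumption that $\Lambda$ is not tight.

\textit{Case 1: there is a fixed singular point.}
Then $H \cdot r = 0$, so $\rk \Lambda \ge 2$ and
\[
\delta_r (D_1 + \cdots + D_s) = \delta_r (H) = 2 N.
\]
If $\rk \Lambda \ge 3$, this contradicts Lemma~\ref{lem:ineq}.
If $\rk \Lambda = 2$, then $- \det \Lambda$ divides $2 N$.
It is at most $12$ in (A).
In (B) it is a nonsquare which is at most $44$ and different from $40$.
So $\Lambda$ is tight by Lemma~\ref{lem:tight}(3).

\textit{Case 2: there is no fixed singular point.}
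Then $V$ is smooth of index $\iota \le 2$.
Write $H = \iota A$ with $A \in \Lambda$, and set $n = A^2$.
We have $n \le 10$ if $\iota = 1$, and $n \in \{2, 4\}$ if $\iota = 2$.
In (A) we have $\iota = 1$.
If $\rk \Lambda = 1$, then $\Lambda$ is tight by Lemma~\ref{lem:tight}(1).

Suppose that $\rk \Lambda = 2$.
At least two of the $D_i$ are not proportional to $H$.
One of them, say $D$, satisfies $a := A \cdot D \le \iota n/2$.
By the Hodge index theorem $D^2 < a^2/n \le 4$.
If $D^2 = 0$, then we are in (A) with $a \le 3$, and Lemma~\ref{lem:tight}(2) applies.
So $D^2 = \pm 2$, and $- \det \Lambda$ divides $a^2 \mp 2 n$.
This number is at most $21$ in (A), and at most $45$ in (B).
It is not $40$, since that would force $a$ to be even, hence $a \le 4$ and $n \ge 12$.
So $\Lambda$ is tight by Lemma~\ref{lem:tight}(3).

Suppose that $\rk \Lambda \ge 3$.
Then $s \ge 3$, and a class $e = D_i$ of least degree has $k := H \cdot e \le N/3$.
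Thus $k \le 3$ if $N \le 10$, and $k \in \{2, 4\}$ if $N = 16$.
In both cases $e^2 \le k^2/N \le 1$.
As before $e^2 \ne 0$, so $e$ is a root and $\delta_e (H) = k^2 + 2 N$.
This number is at most $16$ in (A).
In (B) it is at most $29$, or equal to $36$ or $48$.
Each value contradicts Lemma~\ref{lem:ineq}.
\end{proof}

\section{Fibrations, and proofs of the main theorems} \label{sec:fib}

\subsection{Mori fiber spaces over a curve or a surface}

\begin{Prop} \label{prop:fib}
Suppose that $\Lambda$ is anisotropic and $\dim T > 0$.
Then $V$ is a standard conic bundle over $\mbP^2$ with discriminant of degree $d \le 6$.
If $d = 5$, then two classes in $\Lambda$ have odd product.
If $d = 6$, then $\Lambda \cong \langle 2 \rangle \oplus \langle -20 \rangle$.
\end{Prop}

\begin{proof}
If $T$ is a curve, the pullback of a point is a nonzero class of square $0$.
So $T$ is a surface and $S \to T_{\mbK}$ has degree $2$.
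Let $\sigma$ be the covering involution of $S$, and $T'$ the minimal resolution of $T$.
We have $p_g (T') = q (T') = 0$ because $H^1 (\mcO_X) = H^2 (\mcO_X) = 0$.
Hence $\sigma$ is not symplectic, $S/\sigma$ is smooth, and $S \to T_{\mbK}$ factors through $T'_{\mbK}$.

The numerical lattice of $T'$ is unimodular, and it is anisotropic since $\Lambda$ is.
An indefinite unimodular lattice represents zero, so $T'$ has Picard number $1$.
Being dominated by a K3 surface, $T'$ is not of general type.
Thus $T = T' = \mbP^2$.

Let $h \in \Lambda$ be the pullback of a line, so that $h^2 = 2$.
No root is orthogonal to $h$, since its sum with $h$ would have square $0$.
In particular there is no fixed singular point, and $V$ is smooth by Lemma~\ref{lem:fixed}.
For the same reason $k_i := h \cdot D_i \ge 1$ for all $i$.
We have
\[
k_1 + \cdots + k_s = h \cdot H = 12 - d, \qquad \delta_h (D_i) = k_i^2 - 2 D_i^2 \le k_i^2 + 4.
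\]
If $d = 5$, then $h \cdot H$ is odd.

Suppose that $d \ge 6$.
The classes $h$ and $D_i$ span $\Lambda \otimes \mbQ$, and $\rk \Lambda \ge 2$ by Lemma~\ref{lem:tight}(1).
If $\rk \Lambda = 2$, then $- \det \Lambda$ is a nonsquare dividing some positive $\delta_h (D_i) \le 40$.
By Lemma~\ref{lem:tight}(3) it equals $40$.
This forces $d = 6$, $s = 1$ and $D_1^2 = -2$.
Then $h$ and $D_1 - 3 h$ form an orthogonal basis of $\Lambda$, with squares $2$ and $-20$.

It remains to exclude $\rk \Lambda \ge 3$.
In that case we may assume that $h, D_1, D_2$ are linearly independent and that $k_1 \le k_2$.
Then $k_1 \le 3$ and $k_2 \le 5$.
Write $\delta_h = \Delta \psi$ as in Proposition~\ref{prop:div}.
The form $\psi$ is positive definite on $\Lambda/\mbZ h$.
Since $\delta_h (D_1) \le 13 < 4 \Delta$, we have $\psi (D_1) = 1$.

Set $D = D_2 - \langle D_1, D_2 \rangle D_1$ and $m = \psi (D) > 0$.
Both $m$ and $\psi (D_1 + D) = m + 1$ are congruent to $0$ or $1$ modulo $4$, so $4 \mid m$.
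Now $m \Delta \le \delta_h (D_2) \le 29$ gives $m = 4$ and $\Delta = 5$.
Hence $\delta_h (D_1 + D) = 25$ is a square, and the plane spanned by $h$ and $D_1 + D$ represents zero.
This is a contradiction.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main} and Corollary~\ref{cor:main}}

We apply Proposition~\ref{prop:tri}.
In case (1) there is nothing to prove.
In case (2) the index of $C$ is at most $4$, so $k \equiv \pm 1$ modulo the index and $\Pic^k (C) \cong C$.
Thus $X$ and $Y$ are birational.

Consider case (3).
Let $\Lambda_X$ and $\Lambda_Y$ be the lattices of the two pencils, and $S$ the generic member of $|{-K_X}|$.
By Proposition~\ref{prop:torelli} the lattices lie in the same genus, and we may assume that neither is tight.

We claim that they are anisotropic.
Otherwise $\Lambda_X$ contains a primitive class of square $0$ in the closed positive cone.
Its orbit under the geometric Weyl group contains a unique nef class $f$, which is therefore Galois invariant.
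The class $f$ defines a genus one fibration on $S$, and hence on $X$, whose index generates the ideal $f \cdot \Lambda_X$.
This index is at most $4$, so $\Lambda_X$ is tight by Lemma~\ref{lem:tight}(2).
This proves the claim.

By Propositions~\ref{prop:fano} and \ref{prop:fib} and Theorems~\ref{thm:fano} and \ref{thm:conic}, each of $X$ and $Y$ is of one of the following types.
\begin{enumerate}
\item[(i)] It is rational.
\item[(ii)] It is birational to a smooth cubic.
Its lattice has a class of square $6$ or $14$, or two classes with odd product.
\item[(iii)] It is birational to a standard conic bundle over $\mbP^2$ with discriminant of degree $6$.
Its lattice is $\langle 2 \rangle \oplus \langle -20 \rangle$.
\end{enumerate}
By Lemma~\ref{lem:IJ}, $J (X) \cong J (Y)$.
This is a product of Jacobians for type (i) only.
Types (ii) and (iii) cannot occur together: in the genus of $\langle 2 \rangle \oplus \langle -20 \rangle$, all products are even and all squares are congruent to $0$ or $\pm 2$ modulo $5$.

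So $X$ and $Y$ have the same type.
For type (i) they are birational.
For type (ii) they are birational to the same cubic by Theorem~\ref{thm:CG}.
Type (iii) is the second alternative of Theorem~\ref{thm:main}.
Varieties of type (iii) are not solid, and they are not rational by Theorem~\ref{thm:conic}, so Corollary~\ref{cor:main} follows. \qed

\subsection{Proof of Theorem~\ref{thm:solid}}

Every output of the minimal model program on $X$ is a Mori-Fano $3$-fold of degree at most $6$.
By Proposition~\ref{prop:fano}, every K3 pencil on $X$ has tight lattice.
Together with Proposition~\ref{prop:torelli}, this settles case (3) of Proposition~\ref{prop:tri}.
Only case (2) remains.

Since $h^0 (-K_X) \ge 2$ and $H^1 (\mcO_X) = 0$, we can write $-K_X \sim G + G'$, where $G$ is an irreducible general member of a pencil and $G'$ is an effective divisor not containing $G$.
The surface $G$ is not uniruled.
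Otherwise a relative minimal model program would give a Mori fiber space over a positive dimensional base.

Anticanonical divisors are connected because $H^2 (\mcO_X) = 0$.
So adjunction shows that $G' = 0$ and that $G$ has Du Val singularities.
Moreover $H^1 (\mcO_G) = 0$.
Thus $G$ moves in a K3 pencil.
Let $S$ be its K3 surface over $\mbK$.

The class $K_X$ has degree $0$ on the fibers of the genus one fibration, so the pencil is constant on them.
Hence $C$ is the generic fiber of a genus one fibration on $S$.
As $k$ is prime to the index, the relative moduli space $S'$ of stable sheaves of degree $k$ on the fibers is fine.
It is a K3 surface derived equivalent to $S$ over $\mbK$ \cite{Br}, and its generic fiber is $\Pic^k (C)$.
Since $\Pic S$ is tight, $S \cong S'$ by Proposition~\ref{prop:torelli}.
Therefore $\mbC (X) = \mbK (S) \cong \mbK (S') = \mbC (Y)$. \qed

\end{document}
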